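\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\bpf}{\noindent{\sc Proof} : }
\newcommand{\epf}{\hfill$\diamondsuit$\vspace{.5cm}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ct}{C_{\rm tem}}

\title{An Engelbert--Schmidt theorem\\ for the stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For $0<\gamma<3/4$, the equation
$\partial_tX=\frac12\partial_x^2X+|X|^\gamma\dot W$, driven by
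space--time white noise, does not determine the law of its solution.
We study the solutions whose zero set has Lebesgue measure zero. They
exist for every $\gamma\in(0,3/4)$ and every initial condition. For all
but countably many such $\gamma$, they are unique in law from every
initial condition, and their law is the limit under vanishing additive
noise. The proof combines a growth lemma, which turns the condition on
the zero set into a lower bound at all scales, with a convex comparison
between equations with different exponents.
\end{abstract}
{\small{\bf Subject classification:} 60H15, 35R60, 60E15, 60G44.}\\
{\small{\bf Keywords and phrases:} stochastic heat equation, uniqueness
in law, zero set, directionally convex order, zero--noise limit.}

\section{Introduction}
We are concerned with the SPDE
\begin{equation}\label{she}
\partial_tX=\tfrac12\partial_x^2X+|X|^\gamma\dot W,\qquad
X(0,\cdot)=u_0,\qquad t\ge0,\ x\in\R,
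\end{equation}
where $\dot W$ is a space--time white noise and $0<\gamma<3/4$.
Solutions are allowed to take both signs.

Without the space variable, \eqref{she} becomes Girsanov's equation
$dx_t=|x_t|^\gamma dB_t$. For $\gamma<1/2$ this has many solutions,
because a path can either leave the origin or be held there. Engelbert
and Schmidt \cite{ES} showed that there is no other ambiguity: the
solutions which spend zero Lebesgue time at the origin, called
\emph{fundamental}, exist and all have the same law. See \cite{BBC} for a
pathwise version. The proof in \cite{ES} is a time change of Brownian
motion. It does not carry over to \eqref{she}, where each site would
need its own clock while the heat flow couples all sites.

The following is known about \eqref{she} and its relatives.

(i) Mueller, Mytnik and Perkins \cite{MMP} constructed a nonzero solution
from $u_0=0$ for every $\gamma<3/4$; the case $\gamma<1/2$ is in
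\cite{BMP}. Thus uniqueness in law fails in our whole range.

(ii) Pathwise uniqueness holds for $\gamma>3/4$ by Mytnik and Perkins
\cite{MP}, and for $\gamma=3/4$ by Li, Xiong and Yang \cite{LXY}.

(iii) Below $3/4$, uniqueness in law has been obtained for nonnegative
solutions (\cite{M} for $1/2<\gamma<1$; see also \cite{WW}), and for
H\"older coefficients which are bounded away from zero (\cite{H}).

The results in (iii) exclude the mechanism behind (i), which is the
creation of positive and negative mass out of the zero set. They leave
open whether the condition of Engelbert and Schmidt selects a law when
this mechanism is at work. As far as we know, it was not even known
whether any solution starting from $0$ satisfies that condition.

Call a solution of \eqref{she} \emph{fundamental} if the set
$\{(t,x):X(t,x)=0\}$ a.s. has Lebesgue measure zero. We prove that
fundamental solutions exist for every $\gamma\in(0,3/4)$ and every $u_0$
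(Theorem \ref{th:exist}). By (ii), this range is optimal. We then prove
that they are unique in law for every $u_0$, provided $\gamma$ avoids an
at most countable set which does not depend on $u_0$ (Theorem
\ref{th:unique}). For these $\gamma$ the fundamental solution is the
zero--noise limit of \eqref{she} (Corollary \ref{cor:limit}). In one
respect the answer is incomplete: we do not show that the exceptional set
is empty, and our argument does not decide uniqueness at a prescribed
exponent such as $1/2$.

We work with the usual notion of weak solution. Let $\Ct$ be the space of
continuous functions $u$ on $\R$ with
$\sup_xe^{-c|x|}|u(x)|<\infty$ for all $c>0$, and put
$\|u\|=\sup_xe^{-|x|}|u(x)|$. Initial conditions are deterministic
elements of $\Ct$. A solution is a continuous adapted $\Ct$--valued
process, on some filtered probability space carrying a white noise, which
satisfies the equation when tested against functions in
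$C_c^\infty(\R)$. Throughout,
\begin{equation}\label{a}
a=\frac1{2(1-\gamma)},\qquad\text{so that}\qquad 2\gamma a=2a-1
\quad\text{and}\quad \tfrac12<a<2 .
\end{equation}
On the space scale $r$ and the time scale $r^2$, noise and diffusion
balance when $X$ has size $r^a$.

\bigskip
Section \ref{s2} contains the scaling and an interior estimate. In
section \ref{s3} we show that a solution which is much smaller than $r^a$
on a box of size $r$ must, with very high probability, vanish on a set of
positive measure. This gives a lower bound for all fundamental solutions,
and also leads to their existence.

Section \ref{s4} uses the lower bound to show that a fundamental solution
dominates, in a convex order and up to a small error, \emph{every}
solution with a slightly larger exponent. To do so we set aside a small
part of the noise in each box and release it evenly in the next box. This
supplies noise at the zeros of the solution. Uniqueness then follows by
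counting the jumps of an almost monotone function of $\gamma$.

\section{Basic estimates}\label{s2}
Along with \eqref{she} we consider, for $\eps\ge0$,
\begin{equation}\label{sheeps}
\partial_tX=\tfrac12\partial_x^2X+\sigma_\eps(X)\dot W,\qquad
\sigma_\eps(u)=(|u|^{2\gamma}+\eps^2)^{1/2}.
\end{equation}
For $\eps\le1$ these coefficients are continuous and bounded by $2+|u|$.
We use the following standard consequences, see \cite{S}, \cite{MPS} and
\cite[Theorem 1.1]{MP}. Solutions exist from every $u_0\in\Ct$. If
$\|u_0\|\le K$ and $p\ge1$, every solution satisfies
\begin{equation}\label{mom}
\sup_{t\le T}\E|X(t,x)|^p\le Ce^{p|x|},\qquad
\E\sup_{[0,T]\times[-L,L]}|X|^p\le C_L,
\end{equation}
where $C$ depends only on $p,T,K$, and $C_L$ also on $L$. Finally, any
family of solutions with a fixed initial condition and $\eps\to0$ is
tight in $C(\R_+;\Ct)$, and its limit points solve \eqref{she}.

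The \emph{box} with centre $z=(t,x)$ and radius $r$ is
$Q(z,r)=[t-r^2,t+r^2]\times[x-r,x+r]$. Its measure is $4r^3$. We write
$Q_r=Q(0,r)$, and $kB=Q(z,kr)$ if $B=Q(z,r)$.

\begin{definition}
A local solution is a continuous adapted random field $X$ on $Q_1$ such
that, for some $\eps\ge0$, some white noise $W$, and all smooth $\varphi$
with compact support in the interior of $Q_1$,
\begin{equation}\label{weak}
-\int X\,(\partial_t+\tfrac12\partial_x^2)\varphi
=\int\varphi\,\sigma_\eps(X)\,dW\quad\text{a.s.}
\end{equation}
It is active if, a.s., $\sigma_\eps(X)>0$ almost everywhere in $Q_1$.
\end{definition}

If $X$ solves \eqref{sheeps} and $Q(z,r)\subset\R_+\times\R$, then by
\eqref{a}
$$X^{z,r}(t',x')=r^{-a}X(t+r^2t',x+rx')$$
is a local solution, with $\eps r^{1/2-a}$ in place of $\eps$. It is
active if $\eps>0$, and also if $\eps=0$ and $X$ is fundamental.

\begin{lemma}\label{le:int}
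Let $X$ be a local solution, $\frac12\le s<s'\le1$ and $v>0$. There is a
random variable $\Xi\ge0$, with $\E\,\Xi^p\le C_p$ for all $p\ge1$, such
that a.s. on the event $\{\sup_{Q_{s'}}\sigma_\eps(X)\le v\}$,
$$\sup_{Q_s}|X|\le C_{s,s'}\Big(\int_{Q_{s'}}|X|+v\,\Xi\Big).$$
The constants depend only on their subscripts.
\end{lemma}
\bpf
Let $N$ be the convolution of the heat kernel with
$(\sigma_\eps(X)\wedge v)\one_{Q_{s'}}\dot W$, and let
$\Xi=v^{-1}\sup_{Q_1}|N|$. The moment bounds follow from the
Burkholder--Davis--Gundy inequality and Kolmogorov's criterion. A
stochastic integral vanishes a.s. on the event where its quadratic
variation vanishes. Applying this to \eqref{weak}, for a countable dense
set of $\varphi$, we see that on the stated event $X-N$ solves the heat
equation in the interior of $Q_{s'}$. The interior estimate
$\sup_{Q_s}|X-N|\le C_{s,s'}\int_{Q_{s'}}|X-N|$ gives the claim.
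\epf

\section{Solutions with a negligible zero set}\label{s3}
In this section constants may depend on $\gamma$, but not on the local
solution or on $\eps$. Put $\EE(B)=\int_B\sigma_\eps(X)^2$. Since $a<2$,
we can fix $b$ with $\max(a,1)<b<2$. Then
$$b':=\frac{2b-1}{\max(2\gamma,1)}>b .$$
Fix $\beta>0$ and then $c>0$ so small that
\begin{equation}\label{bc}
b(1+2\beta)+2c<b',\qquad 3c<2\beta(2-b).
\end{equation}
A box $B$ of radius $r$ will be called \emph{quiet} if
$\EE(2B)<r^{2b+2}$. We first show that most subboxes of a quiet box are
quiet. Each subbox which is not quiet creates mass of one sign or the
other, and too many of them would be noticed on the larger scale.

\begin{lemma}\label{le:growth}
Let $X$ be a local solution and let $B$ be a box of radius $R$ with
$2B\subset Q_{1/2}$. Suppose that $R^{1+2\beta}\le r\le R^{1+\beta}$ and
that $R/r$ is an integer. Divide $B$ into $(R/r)^3$ boxes $B_j$ of radius
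$r$. If $R$ is small enough, the following event has probability at most
$\exp(-R^{-c})$: the box $B$ is quiet, $\sup_{2B}|X|\le R^{-c}$, and a
fraction at least $R^c$ of the $B_j$ are not quiet.
\end{lemma}
\bpf
Choose smooth functions $0\le\varphi_j\le1$, equal to $1$ on $2B_j$ and
supported in $3B_j\subset2B$, with
$|(\partial_t+\frac12\partial_x^2)\varphi_j|\le Cr^{-2}$. Their supports
have bounded overlap. Consider the martingales
$M_j(t)=\int_{-1}^t\int\varphi_j\sigma_\eps(X)\,dW$, $t\le1$. By
\eqref{weak},
\begin{equation}\label{sumM}
\sum_j|M_j(1)|\le Cr^{-2}\int_{2B}|X| .
\end{equation}

We next use a pathwise form of Burkholder's weak type inequality for the
square function \cite{B}. Let $\mu=r^{b+1}$, and let $T_j$ be the first
time at which $M_j^2+\langle M_j\rangle=\mu^2$, with $T_j=\infty$ if
there is none. Put $H_j=M_j/\mu$ up to time $T_j$, and
$H_j=\operatorname{sgn}M_j(T_j)$ afterwards. Then $|H_j|\le1$. Up to time
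$T_j$, the integral $\int H_jdM_j$ equals
$(M_j^2-\langle M_j\rangle)/(2\mu)\le|M_j|$. At time $T_j$ it equals
$M_j^2/\mu-\mu/2\le|M_j|-\mu/2$. Its increment after $T_j$ is at most
that of $|M_j|$. Hence
$$\int_{-1}^1H_j\,dM_j\le|M_j(1)|-\frac\mu2\one_{\{T_j\le1\}}.$$
If $B_j$ is not quiet, then $\langle M_j\rangle_1\ge\mu^2$, so
$T_j\le1$. Therefore the martingale $S=\sum_j\int H_jdM_j$ satisfies
\begin{equation}\label{S}
S(1)\le\sum_j|M_j(1)|-\frac\mu2\,\#\{j:B_j\text{ is not quiet}\},
\qquad\langle S\rangle_1\le C\EE(2B).
\end{equation}

Suppose that the event in the statement occurs. The average of
$|X|^{2\gamma}$ over $2B$ is then at most $R^{2b-1}$. It follows that the
average of $|X|$ is at most $R^{b'-c}$: use Jensen's inequality if
$\gamma\ge1/2$, and the bound on $\sup_{2B}|X|$ if $\gamma<1/2$. By
\eqref{sumM}, \eqref{S} and the first inequality in \eqref{bc}, for small
$R$,
$$S(1)\le R^3r^{-2}\big(CR^{b'-c}-\tfrac12R^cr^b\big)
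\le-\tfrac14R^{3+c}r^{b-2}\le-\tfrac14R^{\,b+1+c-\beta(2-b)} .$$
At the same time $\langle S\rangle_1\le CR^{2b+2}$. By the exponential
martingale inequality, these two bounds hold together with probability at
most $\exp(-C^{-1}R^{2c-2\beta(2-b)})$. The second inequality in
\eqref{bc} finishes the proof.
\epf

\begin{proposition}\label{pr:lower}
For all $\alpha_0,p\ge1$ there is a constant $C$ such that, for every
active local solution and every $\eta\in(0,1)$,
$$\P\Big(\int_{Q_1}\big(\sigma_\eps(X)^2\wedge1\big)\le\eta,\
\sup_{Q_1}|X|\le\eta^{-\alpha_0}\Big)\le C\eta^p .$$
\end{proposition}
\bpf
We may assume that $\eta$ is small. Call the event $\Omega_0$. On
$\Omega_0$ we have $\eps\le1$, and the set $\{|X|>1\}$ has measure at
most $\eta$.

(a) We first improve the bound on the supremum. Let
$\kappa=\min(c/13,1/5)$ and $\kappa'=(1-\gamma)\kappa/3$. Let
$\alpha\ge\kappa$ and $\frac12\le s<s'\le1$. Apply Lemma \ref{le:int}
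with $v=2\eta^{-\gamma\alpha}$. Outside an event of probability
$O(\eta^p)$ we have $\Xi\le\eta^{-\kappa'}$. Then, on $\Omega_0$, the
bound $\sup_{Q_{s'}}|X|\le\eta^{-\alpha}$ implies
$$\sup_{Q_s}|X|\le C\big(1+\eta^{1-\alpha}+\eta^{-\gamma\alpha-\kappa'}\big)
\le C\eta^{-\alpha+2\kappa'}\le\eta^{-\alpha+\kappa'} .$$
We iterate this along a fixed finite sequence of radii decreasing from
$1$ to $\frac12$. This shows that it suffices to bound the probability of
$$\Omega_1=\Omega_0\cap\Big\{\sup_{Q_{1/2}}|X|\le\eta^{-\kappa}\Big\}.$$

(b) Choose powers of two $r_0\in[\eta^{1/12},2\eta^{1/12})$ and
$r_{k+1}\in[r_k^{1+2\beta},r_k^{1+\beta}]$, $k\ge0$. Divide $Q_{r_0}$
successively into boxes of radii $r_1,r_2,\dots$. On $\Omega_1$ we have
$\sup_{Q_{1/2}}|X|\le r_k^{-c}$ for all $k$, and
$$\EE(Q_{1/2})\le2\eta^{1-2\kappa}<\eta^{1/2}\le r_0^{2b+2},$$
so that $Q_{r_0}$ is quiet. Outside an event of probability at most
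$\sum_kr_k^{-3}\exp(-r_k^{-c})=O(\eta^p)$, the event of Lemma
\ref{le:growth} occurs for none of our boxes.

On the remaining part of $\Omega_1$, let $\Gamma_k$ be the union of the
boxes of generation $k$ which are quiet and whose ancestors are all
quiet. Then $|\Gamma_{k+1}|\ge(1-r_k^c)|\Gamma_k|$, so
$\bigcap_k\Gamma_k$ has positive measure. A point of this set lies, for
each $k$, in a box of radius $2r_k$ on which the average of
$\sigma_\eps(X)^2$ is at most $r_k^{2b-1}$. By continuity,
$\sigma_\eps(X)$ vanishes at that point. Since $X$ is active, this part
of $\Omega_1$ has probability zero.
\epf

The bound just obtained is uniform in $\eps$, so it passes to the limit
$\eps\to0$. We now show that it forces the zero set of the limit to be
negligible.

\begin{theorem}\label{th:exist}
Let $0<\gamma<3/4$ and $u_0\in\Ct$. For $\eps>0$ let $X^\eps$ be any
solution of \eqref{sheeps} starting from $u_0$. Every limit point in law
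of $X^\eps$, as $\eps\to0$, is a fundamental solution of \eqref{she}. In
particular, fundamental solutions exist.
\end{theorem}
\bpf
Let $X$ be a limit point. For $z\in(0,\infty)\times\R$, let $k_0$ be such
that $Q(z,2^{-k_0})\subset\R_+\times\R$. For $k\ge k_0$ put
$X_k=X^{z,2^{-k}}$ and
$$I_k=\int_{Q_1}(|X_k|^{2\gamma}\wedge1),\qquad S_k=\sup_{Q_1}|X_k|,
\qquad\nu_k=|\{X_k\ne0\}\cap Q_1| .$$
Let $\eta\le1/6$. Apply Proposition \ref{pr:lower}, with $2\eta$ in place
of $\eta$ and $\alpha_0=2$, to the rescalings of $X^\eps$, and let
$\eps\to0$. Since the event below is open, we obtain
\begin{equation}\label{limlower}
\P(I_k<\eta,\ S_k<1/\eta)\le C\eta\qquad\text{for all }k\ge k_0 .
\end{equation}

By the Lebesgue differentiation theorem for parabolic boxes and Fubini's
theorem, almost every $z$ has the property that $\nu_k\to0$ a.s. on
$\{X(z)=0\}$. It suffices to show that $\P(X(z)=0)=0$ for such a $z$. As
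$I_k\le\nu_k$, the task is to control $S_k$.

Lemma \ref{le:int}, applied to $X_k$ with $v=2^{j\gamma}$, $j\ge0$, gives
$$S_{k+1}\le C_0\big(\nu_kS_k+2^{j\gamma}\Xi_{k,j}\big)
\qquad\text{on }\{S_k\le2^j\}.$$
Put $\xi_k=\sum_{j\ge0}(C_02^{j\gamma}\Xi_{k,j}-2^j/8)^+$. The $j$-th
term has expectation at most $C_p2^{j(\gamma p-p+1)}$. Taking
$p>1/(1-\gamma)$, we get $\E\xi_k\le C$. The smallest $j\ge0$ with
$S_k\le2^j$ satisfies $2^j\le1+2S_k$. Hence
$$S_{k+1}\le\big(C_0\nu_k+\tfrac14\big)S_k+1+\xi_k .$$
On $\{X(z)=0\}$ the factor in front of $S_k$ is eventually at most $1/2$.
So, on this event, for all large $k$,
$$S_k\le S_k':=3+\sum_{i=k_0}^{k-1}2^{i+1-k}\xi_i,
\qquad\text{and}\qquad\E S_k'\le C .$$
Fatou's lemma, \eqref{limlower} and Markov's inequality now give
$$\P(X(z)=0)\le\liminf_k\P(I_k<\eta,\ S_k\le S_k')\le C\eta .$$
Since $\eta$ is arbitrary, the proof is complete.
\epf

With $u_0=0$, Theorem \ref{th:exist} gives another proof of the failure
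of uniqueness in $\Ct$. It does not use the construction of \cite{MMP}.

\section{Comparison between exponents and uniqueness in law}\label{s4}
We compare solutions by means of functions whose second partial
derivatives are all nonnegative. That interacting diffusions preserve
this cone is an idea of Cox, Fleischmann and Greven \cite{CFG}. It was
carried over to Lipschitz SPDEs in \cite{JKM}.

\begin{definition}
A test functional is a map
$F(X)=g(\int X\varphi_1,\dots,\int X\varphi_n)$, where the
$\varphi_l\in C_c^\infty((0,\infty)\times\R)$ are nonnegative, and $g$ is
smooth, has bounded derivatives of all orders $\ge1$, and satisfies
$\partial_j\partial_kg\ge0$ for all $j,k$.
\end{definition}

Most of this section goes into the proof of the next statement.

\begin{proposition}\label{pr:comp}
Let $F$ be a test functional, $K\ge1$ and $\delta>0$. There is $\theta>0$
with the following property. Suppose that $0<\gamma<\gamma'<3/4$ and
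$$\gamma'-\gamma\le\theta,\qquad\|u_0\|\le K,\qquad\|v_0\|\le K,\qquad
\|u_0-v_0\|\le\theta .$$
Let $X$ be a fundamental solution with exponent $\gamma$ starting from
$u_0$, and let $Y$ be any solution with exponent $\gamma'$ starting from
$v_0$. Then $\E F(Y)\le\E F(X)+\delta$.
\end{proposition}

Choose integers $T,L_0$ such that the $\varphi_l$ are supported in
$(0,T)\times(-L_0,L_0)$. Let $L>L_0$ be an integer, $M>Ke^L$ and
$\lambda\in(0,1)$, and assume that
\begin{equation}\label{close}
M^{2(\gamma'-\gamma)}\le1/\lambda .
\end{equation}
From now on $C$ depends only on $F$ and $K$, and $C_L$ may also depend on
$L$. There will be two small scales $h\le r$, both powers of two. We write
$o(1)$ for a quantity which vanishes when first $h\to0$ and then $r\to0$,
everything else being fixed. The number $a$ is still the one attached to
$\gamma$. Put
$$\kappa=\frac{\gamma'-\gamma}5,\qquad\ell=r^{a-2\kappa},\qquad
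q=4r^{2a+2+2\kappa}.$$

Divide $D=[0,T]\times[-L,L]$ into boxes $B$ of radius $r$, now taken
closed on the left and open on the right in both variables. Let $B^+$ be
the translate of $B$ by $2r^2$ in time. By \eqref{a} we have
$2\gamma'(a-2\kappa)=2a-1+(10a-4\gamma')\kappa$, and hence
\begin{equation}\label{ell}
\ell^{2\gamma'}\le r^{2a-1+2\kappa}=q/|B| .
\end{equation}

We carry out the same construction for the two processes $U=X$ and
$U=\lambda^8Y$. Each satisfies
$\partial_tU=\frac12\partial_x^2U+\Sigma\dot W$ for some $\Sigma\ge0$.
On $D$ we define a predictable field $0\le\zeta\le\Sigma$, which is the
part of the noise to be set aside.

For $U=X$ we have $\Sigma^2=|U|^{2\gamma}$. In each box $B$ we put
$\zeta^2=(1-\lambda)(|U|^{2\gamma}\wedge r^{2a-1})$ until the time when
the integral of $\zeta^2$ over the elapsed part of $B$ reaches $q$, and
$\zeta=0$ afterwards. Thus
\begin{equation}\label{varX}
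\Sigma^2-\zeta^2\ge\lambda|U|^{2\gamma}.
\end{equation}

For $U=\lambda^8Y$ we have
$\Sigma^2=\lambda^{16(1-\gamma')}|U|^{2\gamma'}\le\lambda^4|U|^{2\gamma'}$.
We put $\zeta=\Sigma\one_{\{|U|<\ell\}}$. By \eqref{ell} and
\eqref{close},
\begin{equation}\label{varY}
\zeta^2\le q/|B|,\qquad\text{and}\qquad
\Sigma^2-\zeta^2\le\lambda^3|U|^{2\gamma}\one_{\{|U|\ge\ell\}}
\quad\text{where }|U|\le M .
\end{equation}

In both cases $\zeta\le r^{a-1/2}$. After adjoining an independent white
noise and rotating, we can write
$\Sigma\dot W=(\Sigma^2-\zeta^2)^{1/2}\dot W^1+\zeta\dot W^2$ on $D$,
with independent white noises $W^1,W^2$. Let $x_i=ih$ run over the lattice
points in $(-L,L)$, let $J_i=[x_i,x_i+h)$, and define
\begin{equation}\label{lattice}
\begin{split}
du_i&=\Big(\frac{u_{i+1}-2u_i+u_{i-1}}{2h^2}
+\sum_B\frac{\one_{B^+}(t,x_i)}{|B|}\,m_B\Big)dt
+\frac1h\int_{J_i}(\Sigma^2-\zeta^2)^{1/2}\,W^1(dt,dx),\\
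dm_B&=\int\one_B\,\zeta\,W^2(dt,dx),\qquad\qquad
dy_l=h\sum_i\varphi_l(t,x_i)\,u_i\,dt .
\end{split}
\end{equation}
The initial values are $u_i(0)=U(0,x_i)$ and $m_B(0)=y_l(0)=0$. At the
two boundary sites we prescribe the values $U(t,\pm L)$. So $m_B$
collects noise in $B$ and releases it evenly over $B^+$. This moves the
solution by much less than $\ell$.

\begin{lemma}\label{le:approx}
Let $e(t)=\max_i\sup_{x\in J_i}|u_i(t)-U(t,x)|$. In both cases,
$$\P\Big(\sup_{t\le T}e(t)\ge2r^{a-\kappa}\Big)=o(1).$$
\end{lemma}
\bpf
Let $f_k$ be the orthonormal sine basis on $[-L,L]$, and
$\omega_k=\pi^2k^2/(8L^2)$. For $z=(t,x)\in D$ and $w=(t',x')\in\R^2$,
put
$$G(z,w)=\one_{\{t'<t\}}\sum_{k\ge1}e^{-\omega_k(t-t')}f_k(x)f_k(x').$$
Let $d$ be the parabolic distance, $d(z,w)=|t-t'|^{1/2}+|x-x'|$.
Parseval's identity and the bound $\sum_kk^{-2}\min(1,k^2d^2)\le Cd$ give
\begin{align}
\int_D|G(z,w)-G(z',w)|^2dw&\le C_L\,d(z,z'),\label{G1}\\
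\int_D|G(z,w)-G(z,w+w')|^2dw&\le C_L\,d(0,w').\label{G2}
\end{align}

For $w\in B$, let $H(z,w)$ be $G(z,w)$ minus the average of $G(z,\cdot)$
over $B^+$. Put $Z(z)=\int_DH(z,w)\zeta(w)W^2(dw)$. Since
$B^+-B\subset Q_{2r}$, Jensen's inequality and \eqref{G2} give
$\int_DH(z,w)^2dw\le C_Lr$. By Jensen's inequality again, $H$ also
satisfies \eqref{G1}. As $\zeta\le r^{a-1/2}$, Kolmogorov's criterion on
each rescaled box shows that $\E\sup_B|Z|^p=O(r^{ap})$ for every $p$,
uniformly in $B$. There are $O(r^{-3})$ boxes. Hence
$\P(\sup_D|Z|>r^{a-\kappa})\to0$ as $r\to0$.

Since $U$ is continuous, it remains to show that, for fixed $r$, the
lattice solution converges uniformly in probability to $U-Z$ as $h\to0$.
This is a linear case of the approximation in \cite{G}. The field $U-Z$
is the sum of three terms: the solution of the heat equation in $D$ with
the initial and lateral values of $U$; the integral of $G$ against
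$(\Sigma^2-\zeta^2)^{1/2}\dot W^1$; and the integral of $G$ against
$\sum_Bm_B\one_{B^+}/|B|$. The lattice solution has the corresponding
decomposition.

The first terms converge uniformly, path by path, by the classical
convergence of finite differences for continuous data. In the other two,
$G$ is replaced by a kernel $G^h$. It is obtained by keeping only
$k<2L/h$, rounding $x'$ down to the lattice, and replacing $\omega_k$ by
$h^{-2}(1-\cos\frac{\pi kh}{2L})\in[4\pi^{-2}\omega_k,\omega_k]$. These
kernels satisfy \eqref{G1} uniformly in $h$, and
$G^h(z,\cdot)\to G(z,\cdot)$ in $L^2(D)$ for each $z$. So the second
terms converge uniformly in probability, by \eqref{mom} and Kolmogorov's
criterion. The third terms converge uniformly by the Cauchy--Schwarz
inequality.
\epf

Both systems \eqref{lattice} will be compared with a single reference
diffusion. Choose $s\in C_c^\infty((-3M,3M))$ such that
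$$0\le s(v)\le\lambda|v|^\gamma,\qquad s(v)=0\ \text{ if }|v|\le\ell/4,
\qquad s(v)=\lambda|v|^\gamma\ \text{ if }\ell/2\le|v|\le2M .$$
The reference diffusion has state $\xi=(u,m,y)$. Its drift is that of
\eqref{lattice}, but with zero boundary values. The coordinate $u_i$ has
noise $h^{-1/2}s(u_i)\,d\beta_i$, with independent Brownian motions
$\beta_i$, and the other coordinates have no noise. The drift is of the
form $A(t)\xi$, where the matrix $A(t)$ is piecewise smooth in $t$ and
has nonnegative off--diagonal entries. Put
$$\Psi(t,\xi)=\E\big[g(y(T))\,\big|\,\xi(t)=\xi\big],\qquad
\Phi(t,\xi,\tau)=\E\,\Psi\big(t,u,(m_B+\sqrt{\tau_B}\,N_B)_B,y\big),$$
where $\tau_B\in[0,q]$ and the $N_B$ are independent standard Gaussian
variables. Let $\chi^l(t)\ge0$ solve $-\dot\chi^l=A(t)^{\top}\chi^l$,
with $\chi^l(T)$ the unit vector of the coordinate $y_l$. Put
$\chi=\sum_l\chi^l$.

\begin{lemma}\label{le:value}
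All second partial derivatives of $\Phi$ in $\xi$ are nonnegative. For
small $r$,
\begin{equation}\label{Phi}
|\partial_k\Phi|\le C\chi_k(t)\ \text{ for every coordinate }k,\qquad
|\Phi|\le C\Big(M+\sum_k\chi_k(t)|\xi_k|\Big).
\end{equation}
Moreover $\chi_{y_l}=1$, $\chi_{m_B}\le C$, and $\chi_{m_B}$ vanishes
after the end of $B^+$. If $i_\pm$ are the sites next to the boundary,
then
\begin{equation}\label{chi}
\chi_{u_i}\le Ch,\qquad\sum_ie^{|x_i|}\chi_{u_i}\le C,\qquad
\int_0^T\frac{\chi_{u_{i_\pm}}(t)}{2h^2}\,dt\le Ce^{-2L}.
\end{equation}
\end{lemma}
\bpf
Write the generator as
$\mathcal L=\sum_k(A\xi)_k\partial_k+\frac12\sum_k\alpha_k(\xi_k)\partial_k^2$.
By differentiability of the stochastic flow, $\Psi$ is smooth in $\xi$
with bounded derivatives of all orders $\ge1$. It satisfies
$\partial_t\Psi+\mathcal L\Psi=0$ except at finitely many times.
Differentiating, we find for $V_k=\partial_k\Psi$ and
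$V_{jk}=\partial_j\partial_k\Psi$ that
\begin{align*}
-\partial_tV_k&=\big(\mathcal L+\tfrac12\alpha_k'\partial_k\big)V_k
+\sum_iA_{ik}V_i,\\
-\partial_tV_{jk}&=\big(\mathcal L+\tfrac12\alpha_j'\partial_j
+\tfrac12\alpha_k'\partial_k\big)V_{jk}
+\tfrac12\one_{\{j=k\}}\alpha_j''V_{jj}
+\sum_i(A_{ij}V_{ik}+A_{ik}V_{ji}).
\end{align*}
In each equation the operator in parentheses generates a nonexplosive
diffusion. The coefficients of order zero are bounded, and those which
link different components are nonnegative. Bounded solutions with
nonnegative terminal values are therefore nonnegative: apply the
Feynman--Kac formula to each component, and Gronwall's lemma to the
supremum of the negative parts. This gives $V_{jk}\ge0$. Applied to
$C\chi_k\pm V_k$, it gives $|V_k|\le C\chi_k$. Both properties pass to
$\Phi$.

Let $p^h_t(i,j)$ be the symmetric transition function of the walk which
jumps to each neighbour at rate $1/(2h^2)$ and is killed at $\pm L$. Then
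$$\chi_{u_i}(t)=h\sum_{l,j}\int_t^Tp^h_{t'-t}(j,i)\,\varphi_l(t',x_j)\,dt'.$$
This gives the first bound in \eqref{chi}. The maximal displacement of
the walk up to time $T$ has exponential moments of every order, uniformly
in $h\le1$. This gives the second bound. It also gives the third, because
$\int_0^Tp^h_t(j,i_\pm)/(2h^2)\,dt$ is the probability of being killed at
$\pm L$ before time $T$, and only $|x_j|\le L_0$ contributes. The claims
on $\chi_{m_B}$ follow from
$\chi_{m_B}(t)=|B|^{-1}\int_t^T\sum_i\one_{B^+}(t',x_i)\chi_{u_i}(t')\,dt'$.

Finally, since the drift is linear, the reference diffusion satisfies
$$y_l(T)=\chi^l(t)\cdot\xi(t)
+h^{-1/2}\sum_i\int_t^T\chi^l_{u_i}\,s(u_i)\,d\beta_i .$$
By \eqref{chi} the last term has variance at most $CM^2$. The Gaussian
variables in $\Phi$ contribute a variance of at most $C\sum_Bq$, which is
at most $C$ for small $r$. As $g$ grows at most linearly, the second
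bound in \eqref{Phi} follows.
\epf

\noindent{\sc Proof of Proposition \ref{pr:comp}} :
Let $\xi(t)$ be the solution of \eqref{lattice}, and define
$$\tau_B(t)=q-\langle m_B\rangle_t\quad\text{if }U=X,\qquad\quad
\tau_B(t)=q\,\frac{|B\cap((t,\infty)\times\R)|}{|B|}
\quad\text{if }U=\lambda^8Y .$$
In both cases $\tau_B(0)=q$. The sum $\langle m_B\rangle+\tau_B$ is
constant in the first case. It is nonincreasing in the second, by
\eqref{varY}. Let $\rho$ be the minimum of $T$ and the first time $t$ at
which one of the following holds:
$$\sup_{|x|\le L}|U(t,x)|\ge M;\qquad e(t)\ge2r^{a-\kappa};\qquad
\text{some box $B$ ends at $t$ and }\tau_B(t)>0 .$$

The third alternative can only occur for $U=X$. This is the one place
where we use that $X$ is fundamental. Apply Proposition \ref{pr:lower},
with $\eta=r^\kappa$ and $\alpha_0=3/\kappa$, to the rescaling of $X$ on
each of the $O(r^{-3})$ boxes. On $\{\sup_D|X|<M\}$, outside an event of
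probability $o(1)$, we get for all $B$
$$(1-\lambda)\int_B\big(|X|^{2\gamma}\wedge r^{2a-1}\big)
\ge(1-\lambda)\,r^{2a+2+\kappa}\ge q,$$
so that every $\tau_B$ reaches $0$ in time. Together with Lemma
\ref{le:approx}, this shows that in both cases
\begin{equation}\label{fail}
\P\Big(\rho<T,\ \sup_D|U|<M\Big)=o(1).
\end{equation}

We now apply It\^o's formula to $\Phi_t=\Phi(t,\xi(t),\tau(t))$. We have
$\partial_{\tau_B}\Phi=\frac12\partial_{m_B}^2\Phi$. The drift $A(t)\xi$
involves $m_B$ only after $B$ has ended, and at such times $t<\rho$ we
have $\tau_B(t)=0$. Hence $\partial_t\Phi+\mathcal L\Phi=0$ at the points
$(t,\xi(t),\tau(t))$, for almost all $t<\rho$. The martingales in
\eqref{lattice} are mutually orthogonal. So, up to time $\rho$,
\begin{equation}\label{ito}
\begin{split}
d\Phi_t={}&d(\text{martingale})
+\sum_\pm\frac{U(t,\pm L)}{2h^2}\,\partial_{u_{i_\pm}}\Phi\,dt
+\frac12\sum_B\partial^2_{m_B}\Phi\;d\big(\langle m_B\rangle+\tau_B\big)\\
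&+\frac1{2h^2}\sum_i\partial_{u_i}^2\Phi
\int_{J_i}\big(\Sigma^2-\zeta^2-s(u_i)^2\big)\,dx\,dt .
\end{split}
\end{equation}
By \eqref{mom}, \eqref{Phi} and \eqref{chi}, the expected absolute
contribution of the boundary term is at most $Ce^{-L}$.

Before time $\rho$ we have $|u_i-U|\le2r^\kappa\ell$ on $J_i$. Thus
$|u_i|/|U|=1+O(r^\kappa)$ wherever $|u_i|$ or $|U|$ is at least $\ell/4$.
For small $r$, the definition of $s$ then gives
$$\lambda^3|U|^{2\gamma}\one_{\{|U|\ge\ell\}}\le s(u_i)^2
\le\lambda|U|^{2\gamma}\qquad\text{on }J_i .$$
By \eqref{varX}, \eqref{varY} and Lemma \ref{le:value}, the last two
terms of \eqref{ito} are nonnegative for $U=X$ and nonpositive for
$U=\lambda^8Y$. Marking the two cases by superscripts, we obtain
\begin{equation}\label{sandwich}
\E\Phi^X_\rho\ge\Phi^X_0-Ce^{-L},\qquad
\E\Phi^Y_\rho\le\Phi^Y_0+Ce^{-L},\qquad
|\Phi_0^X-\Phi_0^Y|\le C\|u_0-\lambda^8v_0\| .
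\end{equation}
The last inequality comes from \eqref{Phi} and \eqref{chi}.

It remains to relate $\Phi_\rho$ to $F(U)$. On $\{\rho=T\}$ we have
$\Phi_\rho=g(y(T))$, which differs from $F(U)$ by at most
$C(r^{a-\kappa}+Mh)$. In any case $|u_i(\rho)|\le M+1$ and
$|y_l(\rho)|\le CM$. At any given time, the products $\chi_{m_B}m_B$
vanish outside two time layers of boxes. So \eqref{Phi} gives
$$|\Phi_\rho|\le CM+C_Lr^{-1}\max_B\sup_t|m_B(t)| .$$
Since $\E\sup_t|m_B|^6\le Cq^3$, the last term has expectation at most
$C_Lr^{-3/2}q^{1/2}=o(1)$. Also $|F(U)|\le C(1+\sup_D|U|)$. By
\eqref{fail} and \eqref{mom},
$$|\E\Phi_\rho-\E F(U)|
\le C\,\E\Big[\sup_D|U|\,;\ \sup_D|U|\ge M\Big]+o(1)
\le\frac{C_L}M+o(1).$$

We insert this into \eqref{sandwich}, and let $h\to0$ and then $r\to0$.
Since $|\E F(\lambda^8Y)-\E F(Y)|\le C(1-\lambda)$, the result is
$$\E F(Y)\le\E F(X)+Ce^{-L}+\frac{C_L}M+C(1-\lambda)+C\|u_0-v_0\| .$$
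The constants do not depend on $\gamma$ or $\gamma'$. Choose $L$, $M$ and
$\lambda$, in this order, to make each of the first three error terms at
most $\delta/4$. Then choose $\theta$ so that $C\theta\le\delta/4$ and
$M^{2\theta}\le1/\lambda$. The last condition ensures \eqref{close}.
\epf

We can now prove the main theorem. The passage from a comparison between
distinct parameters to a statement about all but countably many
parameters is a familiar device, see for instance \cite{HP}.

\begin{theorem}\label{th:unique}
There is an at most countable set $\NN\subset(0,3/4)$ with the following
property. For every $\gamma\in(0,3/4)\setminus\NN$ and every
$u_0\in\Ct$, equation \eqref{she} has a fundamental solution, and any two
fundamental solutions have the same law.
\end{theorem}
\bpf
Existence is Theorem \ref{th:exist}. For a test functional $F$ and
integers $K,j\ge1$, let $\NN(F,K,j)$ be the set of $\gamma$ for which
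there are an initial condition with $\|u_0\|\le K$, and fundamental
solutions $X,Y$ with exponent $\gamma$ starting from $u_0$, such that
$\E F(Y)>\E F(X)+2/j$.

Suppose that this set is uncountable, and choose such a triple
$(u_0,X,Y)$ for each of its elements. Take $\theta$ from Proposition
\ref{pr:comp}, with $\delta=1/j$. Since $(\Ct,\|\cdot\|)$ is separable,
there are infinitely many exponents in the set which lie within $\theta$
of each other, and whose initial conditions also lie within $\theta$ of
each other. Take $N$ of them, $\gamma_1<\dots<\gamma_N$, with solutions
$X_i,Y_i$. Then
$$\E F(X_{i+1})+\frac2j<\E F(Y_{i+1})\le\E F(X_i)+\frac1j .$$
Hence $\E F(X_N)\le\E F(X_1)-(N-1)/j$. For large $N$ this contradicts
\eqref{mom}. So $\NN(F,K,j)$ is at most countable.

Next, countably many test functionals suffice to determine the law of a
solution. Indeed, choose nonnegative
$\varphi_1,\varphi_2,\ldots\in C_c^\infty((0,\infty)\times\R)$ which
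separate continuous functions. For each $n$, let
$g_n(y)=(1+(y_1+\dots+y_n)^2)^{1/2}$, and let $f$ run through a countable
subset of $C_c^\infty(\R^n)$ which is dense for the uniform norm. All
second partial derivatives of $g_n$ are strictly positive. So $g_n$, and
$f+kg_n$ for a large enough integer $k$, define test functionals. Their
expectations determine the law of
$(\int X\varphi_1,\dots,\int X\varphi_n)$.

Let $\NN$ be the union of the sets $\NN(F,K,j)$ over this countable
family of functionals and all $K,j$. If $\gamma\notin\NN$, two
fundamental solutions with the same initial condition give the same
expectation to every functional of the family. They therefore have the
same law.
\epf

\begin{corollary}\label{cor:limit}
Let $\gamma\in(0,3/4)\setminus\NN$ and $u_0\in\Ct$. For $\eps>0$ let
$X^\eps$ be any solution of
$$\partial_tX^\eps=\tfrac12\partial_x^2X^\eps+|X^\eps|^\gamma\dot W
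+\eps\dot W',\qquad X^\eps(0,\cdot)=u_0,$$
with independent white noises $W,W'$. As $\eps\to0$, $X^\eps$ converges
in law in $C(\R_+;\Ct)$ to the fundamental solution $X$ of \eqref{she}.
If $u_0=0$, then $X$ is a.s. not identically zero, and the field
$r^{-a}X(r^2t,x_0+rx)$ has the same law as $X$ for all $r>0$ and
$x_0\in\R$.
\end{corollary}
\bpf
The process $X^\eps$ solves \eqref{sheeps} with the white noise
$(|X^\eps|^\gamma\dot W+\eps\dot W')/\sigma_\eps(X^\eps)$. The family is
tight. By Theorems \ref{th:exist} and \ref{th:unique}, all its limit
points are fundamental and have the same law. If $u_0=0$, the rescaled
field is again a fundamental solution starting from $0$, so Theorem
\ref{th:unique} applies to it.
\epf

\end{document}
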